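\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\tO}{\widetilde O}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Zero Submatrices of Low-Rank Real Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lovett conjectured in 2013 that a real $n\times n$ matrix of rank $r$ with at most $\eps n^2$ nonzero entries has an all-zero submatrix of side $n\exp(-O(\sqrt{\eps r}))$. We prove this up to a factor $\log^{O(1)}r$ in the exponent, for all $\eps$ between $1/r$ and an absolute constant, and over every field of characteristic zero. Nothing is assumed about the signs or magnitudes of the entries. For constant $\eps$ the best previous bound in this generality was $n\exp(-O(r))$. The proof combines a new bound on the number of zero-patterns of a linear space, in which the dimension is replaced by a codimension, with a fourth moment inequality for inner products of independent random vectors.
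\end{abstract}

\section{Introduction}
This paper is concerned with the following parameter of a matrix.
\begin{definition}
For an $m\times n$ matrix $S$, let $z(S)$ be the largest $\alpha\in[0,1]$ such that $S$ has an all-zero submatrix with at least $\alpha m$ rows and at least $\alpha n$ columns.
\end{definition}

Matrices that have both low rank and many zeros lie at the heart of the study of the minrank of graphs. Golovnev, Regev and Weinstein \cite{GRW}, over finite fields, and Alon, Balla, Gishboliner, Mond and Mousset \cite{ABGMM}, over all fields, determined the order of the minrank of a random graph by counting the zero-patterns of such matrices. Counting shows that these patterns are rare, but it does not say what they look like. A structural description is needed in order to handle a given graph or matrix, for instance in Valiant's approach to circuit lower bounds \cite{Va}.

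Lovett \cite[Conjecture 5.1]{Lo} proposed such a description in his work on the log-rank conjecture: if $S$ is a real matrix of rank $r$ and at most an $\eps$ fraction of its entries are nonzero, then $z(S)\ge\exp(-O(\sqrt{\eps r}))$. Singer and Sudan \cite{SS} studied the equivalent problem on incidences between points and hyperplanes, and their results give $z(S)\ge\exp(-O(r))$ for $\eps<1/2$. Hunter, Milojevi\'c, Sudakov and Tomon \cite{HMST} proved the conjecture for intersection matrices of set systems. They also obtained $z(S)\ge\exp(-O(\log r+\sqrt{\eps r}))$ for matrices with entries in $\{0\}\cup[1,\infty)$ whose average entry is $\eps\le1/2$. For signed matrices with entries of arbitrary magnitude and constant $\eps$, no bound of the form $\exp(-o(r))$ appears to have been known. Our main result determines the exponent up to a polylogarithmic factor.

\begin{theorem}\label{thm:main}
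There are absolute constants $\eps_0,C>0$ such that the following holds whenever $1/r\le\eps\le\eps_0$. Let $S$ be a matrix of rank at most $r$ over a field of characteristic zero, in which at most an $\eps$ fraction of the entries are nonzero. Then
\[ z(S)\ge\exp\big(-C\sqrt{\eps r}\,\log^C r\big). \]
\end{theorem}

The proof has three parts. We first reweight the rows and columns, so that no short message about a row helps much in predicting its nonzero entries. We then find a subspace of the column space, of codimension roughly $\sqrt{\eps r}$, and a large set of columns, such that no vector of the subspace has much of its norm on the support of any of these columns. This step rests on a fourth moment inequality (Theorem \ref{thm:fourth}). Finally, we show that on a sample of the rows such columns have few distinct supports (Lemma \ref{lem:patterns}), so that many of them share the same one.

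\subsection{Remarks}
\begin{remark}[Tightness of Theorem \ref{thm:main}]
The matrix of intersection sizes of the subsets of $[r]$ of size $\lfloor\sqrt{\eps r}\rfloor$ satisfies the hypothesis and has $z(S)=\exp(-\Omega(\sqrt{\eps r}))$, see \cite{Lo,HMST}. Theorem \ref{thm:main} falls short of the conjecture, as formulated in \cite{HMST}, in two respects: it loses the factor $\log^Cr$, and it requires $\eps\le\eps_0$ rather than $\eps<1/2$.
\end{remark}

\begin{remark}[Origin of the tools]
We scale the rows as in the work of Forster \cite{Fo}, in a form due to Cohen et al.\ \cite{CLMMPS}. Observing a vector through Gaussian noise and controlling its conditional cumulants comes from Eldan's stochastic localization \cite{El}, see also \cite{EM}. Minimizing a functional with an entropy penalty is in the spirit of \cite{GGMT}. The hypothesis of Lemma \ref{lem:patterns} is a unique decoding condition of the kind used for real error-correcting codes \cite{CT}.
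\end{remark}

\paragraph{Paper organization}
Section 2 collects tools and proves the bound on zero-patterns. The fourth moment inequality is proved in Section 3, and Theorem \ref{thm:main} in Section 4. Applications follow in Section 5, and open problems in Section 6.

\section{Preliminaries}
Logarithms are natural unless a base is given. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $\preceq$ for the semidefinite order, and $P_E$ for the orthogonal projection onto $E$. Relative entropy is denoted by $\KL$ and mutual information by $\mathrm I$. We often use the Gibbs variational principle
\begin{equation}\label{eq:gibbs}
\E_{\nu'}f\le\KL(\nu'\|\nu)+\log\E_\nu\exp f,
\end{equation}
in which the two sides differ by $\KL(\nu'\|\nu_f)$, where $\nu_f\propto\nu\exp f$. In particular, $\nu'(B)\ge\alpha$ implies $\nu(B)\ge\exp(-(\KL(\nu'\|\nu)+1)/\alpha)$.

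\begin{lemma}[cf.\ \cite{CLMMPS}]\label{lem:scale}
Let $(a_x)_{x\in X_0}$ be a finite family in $\R^r$ with weights $\tau_x>0$. There are $X\subseteq X_0$ with $\tau(X_0\setminus X)\le r$ and numbers $z_x>0$ such that
$z_x\,a_x^T(\sum_{x'\in X}z_{x'}a_{x'}a_{x'}^T)^{-1}a_x\le\tau_x$ for all $x\in X$. The inverse is taken in the span of $(a_x)_{x\in X}$.
\end{lemma}
\begin{proof}
Start with $X=X_0$. For $Z\subseteq X$ let $\delta(Z)$ be the drop in rank caused by removing $Z$. As long as some nonempty $Z$ has $\tau(Z)\le\delta(Z)$, remove it. This removes weight at most $r$. In the span of the remaining vectors, consider
\[ \psi(t)=\sum_x\tau_xt_x+\log\det\sum_x\exp(-t_x)a_xa_x^T,\qquad t\in[0,\infty)^X. \]
Put $Z_s=\{x:t_x>s\}$. The greedy basis of minimum $t$-weight has weight $\int_0^\infty\delta(Z_s)\,ds$. By the Cauchy--Binet formula, $\psi(t)-\int_0^\infty(\tau(Z_s)-\delta(Z_s))\,ds$ is therefore bounded below. Hence $\psi(t)\to\infty$ as $\|t\|\to\infty$, and $\psi$ has a minimum. There all partial derivatives are nonnegative, which is the claim for $z_x=\exp(-t_x)$.
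\end{proof}

For $\T\in(\R^d)^{\otimes4}$ and $J\subseteq\{1,2,3,4\}$, let $\|\T\|_J$ be the operator norm of $\T$ viewed as a matrix whose rows are indexed by the positions in $J$ and whose columns are indexed by the other positions. Put $N_{ij}(\T)=\max\{\|\T\|_J:i\in J,\ j\notin J\}$.

\begin{lemma}[Haagerup and Pisier \cite{HP}]\label{lem:nck}
Let $\xi$ be a standard Gaussian vector in $\R^d$, and let $Z(\xi)$ be the matrix obtained by contracting positions $3,4$ of $\T$ with $\xi\xi^T-I$. For $p\ge\max(2,\log d)$ we have $(\E\|Z(\xi)\|^p)^{1/p}=O(p)N_{12}(\T)$.
\end{lemma}
This is the iterated noncommutative Khintchine inequality. It is usually stated with $\xi_1\xi_2^T$ in place of $\xi\xi^T-I$, for independent $\xi_1,\xi_2$. Our form follows by writing $\xi_{1,2}=(\xi\pm\xi')/\sqrt2$ and averaging over $\xi'$.

\begin{lemma}\label{lem:sample}
Let $F\subseteq\R^N$ have an orthonormal basis $(f_i)$, let $U\subseteq[N]$, and suppose that $\Delta=\sum_i\|f_i1_U\|^2\ge1/25$. There is $Z\subseteq U$ of size $O(\Delta\log N)$ such that every $f\in F$ vanishing on $Z$ has $\|f1_U\|\le\|f\|/5$.
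\end{lemma}
\begin{proof}
Let $a_x=(f_i(x))_i$ and $B=\sum_{x\in U}a_xa_x^T\preceq I$. Let $Z$ consist of $m$ independent points of $U$, chosen with probabilities $\|a_x\|^2/\Delta$, and put $\hat B=(\Delta/m)\sum_{x\in Z}a_xa_x^T/\|a_x\|^2$. The matrix Bernstein inequality \cite[Theorem 1.4]{Tr}, with norm bound and variance $\Delta/m$, gives $\Pr[\|\hat B-B\|>1/25]\le2N\exp(-\Omega(m/\Delta))$. Any $Z$ with $\|\hat B-B\|\le1/25$ will do.
\end{proof}

The vectors of a $k$-dimensional subspace of $\R^N$ have $N^{O(k)}$ zero-patterns. This is the linear case of the bound of R\'onyai, Babai and Ganapathy \cite{RBG} used in \cite{ABGMM}. Our first key lemma shows that one may, in a sense, pass to a quotient before counting.

\begin{lemma}\label{lem:patterns}
Let $N\ge100$, and let $W_0\subseteq W\subseteq\R^N$ be subspaces with $\dim W-\dim W_0=k$. Call $R\subsetneq[N]$ \emph{light} if $\|v1_R\|\le\|v\|/10$ for all $v\in W_0$. At most $\exp(O(k\log^5N))$ light sets are supports of vectors in $W$.
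\end{lemma}
\begin{proof}
Fix a flag $W_0\subset W_1\subset\dots\subset W_k=W$ and vectors $g_i\in W_{i+1}\setminus W_i$. Put $j_0=\lceil\log_2(25N)\rceil$, $\Gamma_0=N^{4j_0+4}$ and $\Gamma=N^2\Gamma_0$. We describe a light support $R$ to a decoder using $O(k\log^5N)$ bits. The decoder holds an index $i$ and a set $T\subseteq R$, both of which only increase, such that
\begin{equation}\label{eq:inv}
\|v1_{T^c}\|\le(2+i\Gamma)\|v1_{R^c}\|\qquad\text{for all }v\in W_i.
\end{equation}
Initially $i=0$ and $T=\emptyset$. When $i=k$, applying \eqref{eq:inv} to a vector with support $R$ shows that $T=R$.

Let $v^*$ minimize $\|v1_{R^c}\|$ over $v\in g_i+W_i$, and let $\sigma$ be the minimum. Then $v^*1_{R^c}$ is orthogonal to $W_i1_{R^c}$. So \eqref{eq:inv} extends to $W_{i+1}$ as soon as
\begin{equation}\label{eq:goal}
\|v^*1_{T^c}\|\le\Gamma\sigma.
\end{equation}

\emph{The potential.} Consider the quadratic forms $q_T(v)=\min_{w\in W_0}\|(v+w)1_{T^c}\|^2$ and $q_R$ on $W_i/W_0$. They have the same kernel by \eqref{eq:inv}. Let $\Phi\ge0$ be the logarithm of the ratio of their determinants modulo this kernel. Initially $\Phi=0$, and enlarging $T$ does not increase $\Phi$. Increasing $i$ when \eqref{eq:goal} holds adds at most $2\log\Gamma$ to $\Phi$. Indeed, if $\sigma>0$ then the two determinants are multiplied by at most $\Gamma^2\sigma^2$ and by $\sigma^2$ respectively, and if $\sigma=0$ then $v^*$ joins the kernel.

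For the current $T$, write $\bar v=v1_{T^c}$. Let $F$ be the orthogonal complement of $\bar W_0$ in $\bar W_i$, and let $\omega(U)=\sum_l\|f_l1_U\|^2$ for an orthonormal basis $(f_l)$ of $F$. For $f\in F$ and $U\subseteq R\setminus T$ we have $q_T(f)=\|f\|^2$ and $q_{T\cup U}(f)\le\|f\|^2-\|f1_U\|^2$. Hence adding $U$ to $T$ lowers $\Phi$ by at least $\omega(U)$.

\emph{Decoding a coset.} For a subspace $F'\subseteq F$, call $U\subseteq T^c$ \emph{$F'$-harmless} if $\|v1_U\|\le\|v\|/3$ on $\bar W_0\oplus F'$. If $U\subseteq R\setminus T$, then $\|v1_U\|\le\|v\|/9$ on $\bar W_0$. So such a $U$ is $F'$-harmless whenever $\|f1_U\|\le\|f\|/5$ on $F'$. In every coset of $\bar W_0\oplus F'$ fix a \emph{representative} $v$ minimizing $\min_U\|v1_{U^c}\|_\infty$, where $U$ ranges over the $F'$-harmless sets. This choice does not require knowing $R$. Suppose that a member $v'$ of the coset is bounded by $\eta$ outside an $F'$-harmless set. Then $\|v-v'\|\le\frac23\|v-v'\|+2\sqrt N\eta$, and so
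\begin{equation}\label{eq:unique}
\|v-v'\|\le N\eta.
\end{equation}

\emph{One step.} For $\eta\ge\sigma$ let $U(\eta)=\{x\notin T:|v^*(x)|>\eta\}\subseteq R$. Let $\eta_0$ be the least $\eta\ge\sigma$ with $\omega(U(\eta))\le1/25$. The set $U(\eta_0)$ is $F$-harmless, so the representative $v$ of $\bar g_i+\bar W_i$ satisfies $\|v-\bar v^*\|\le N\eta_0$.

Suppose first that $\eta_0\le\Gamma_0\sigma$. The set $\{|v|>2N\eta_0\}$ is contained in $R$ and is determined by its size. We transmit this size and add the set to $T$. Now $|v^*|\le3N\eta_0$ outside $T$. Thus \eqref{eq:goal} holds, and we increase $i$.

Suppose next that $\eta_0>\Gamma_0\sigma$. For $1\le j\le j_0+1$ put $\eta_j=N^{-4j}\eta_0>\sigma$ and $\Delta_j=\omega(U(\eta_j))\in(1/25,N]$. Choose $j\le j_0$ with $\Delta_{j+1}\le2\Delta_j$. Transmit the set $Z$ given by Lemma \ref{lem:sample} for $U(\eta_{j+1})$, and let $F'=\{f\in F:f|_Z=0\}$. Then $U(\eta_{j+1})$ is $F'$-harmless.

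Transmit also a point $x\notin R$ maximizing $|v(x)|$, and let $\rho=|v(x)|\le2N\eta_0$. By \eqref{eq:inv} and the orthogonality noted above, $\|v-\bar v^*\|\le(2+i\Gamma)\sqrt N\rho$. The orthogonal complement of $F'$ in $F$ has dimension at most $|Z|$. So $O(|Z|\log\Gamma)$ bits specify the component of $\bar v^*-v$ in this complement up to an error of $\rho/(2N\Gamma_0)\le\eta_{j+1}$. The decoder now knows a coset of $\bar W_0\oplus F'$ with a member within $\eta_{j+1}$ of $\bar v^*$. By \eqref{eq:unique}, its representative $v''$ satisfies $\|v''-\bar v^*\|\le3N\eta_{j+1}\le\eta_j/4$. Hence $U(\eta_j)\subseteq\{|v''|>\eta_j/2\}\subseteq R$. We transmit the size of this set and add it to $T$. The step used $O(\Delta_j\log^3N)$ bits and lowered $\Phi$ by at least $\Delta_j$.

There are $k$ steps of the first kind, and the total decrease of $\Phi$ is at most $2k\log\Gamma=O(k\log^2N)$. The lemma follows.
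\end{proof}

\section{A Fourth Moment Inequality}
In this section and the next, $r$ is large, $d\le r$, and $\Lambda=(\log r)^{C_0}$ for a large absolute constant $C_0$. The notation $\tO$ hides a power of $\log r$. Neither this power nor the constants hidden by $O$ depend on $C_0$. All random vectors below have sub-Gaussian tails.

\begin{definition}
Let $e$ be a random unit vector in $\R^d$. Put $\Sigma=\E ee^T$ and $M=2\Sigma+r^{-2}I$, so that $\tr M\le3$. We call $e$ \emph{$c$-regular} if
\begin{align}
\log\E\exp(c\,e^TLe)&\le c\tr(LM)&&\text{whenever }0\preceq L\preceq I,\label{eq:R1}\\
\Var(e^TQe)&\le\tr(Q^2M)/c&&\text{for all symmetric }Q.\label{eq:R2}
\end{align}
\end{definition}

\begin{lemma}\label{lem:reg}
Let $\nu$ be a distribution on a finite family of unit vectors in $\R^d$, and let $c>0$. There is a $c$-regular distribution $\nu'$ on this family with $\KL(\nu'\|\nu)\le c\log r$.
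\end{lemma}
\begin{proof}
Let $\nu'$ minimize $\KL(\nu'\|\nu)-c\tr(\Sigma\log\Sigma)$, where $\Sigma=\E_{\nu'}ee^T$. The bound on $\KL$ follows since $0\le-\tr(\Sigma\log\Sigma)\le\log r$. Restrict attention to the support of $\nu'$ and to its span; it suffices to check \eqref{eq:R1} and \eqref{eq:R2} there. We have $-\tr(\Sigma\log\Sigma)=\min_H\{\tr(\Sigma H)+\log\tr\exp(-H)\}$, with the minimum attained at $H_0=-\log\Sigma$. Exchange the two minimizations and use \eqref{eq:gibbs}. This shows that $\nu'\propto\nu\exp(-c\,e^TH_0e)$, and that $H_0$ minimizes
\[ c\log\tr\exp(-H)-\log\sum_e\nu(e)\exp(-c\,e^THe). \]
Comparing $H_0$ with $H_0-L$ and applying the Golden--Thompson inequality gives
\[ \log\E_{\nu'}\exp(c\,e^TLe)\le c\log\tr(\Sigma\exp L) \]
for all symmetric $L$. Now \eqref{eq:R1} follows from $\exp L\preceq I+2L$, and \eqref{eq:R2} by comparing second order terms at $L=0$.
\end{proof}

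An \emph{observation of strength $t$} of a random vector $v$ is the pair $\Theta=(\tau,\sqrt\tau v+\xi)$. Here $\tau$ is uniform on $[t,2t]$, $\xi$ is standard Gaussian, and $v,\tau,\xi$ are independent. Its \emph{residual} is $v-\E[v\mid\Theta]$. The next theorem, our second key result, says that the inner product of a residual with a regular vector has essentially the fourth moment predicted by its variance.

\begin{theorem}\label{thm:fourth}
Let $\Lambda^4\le c\le r$ and $1\le h^2\le r$. Let $e$ be $c$-regular, and let $u$ be an independent random vector with $\E uu^T\preceq I$, $\|u\|^2\le4r$ and $u^TMu\le h^2$. Let $a$ be the residual of an observation of $u$ of strength $t=\Lambda^4/(ch^2)$. Then
\[ \E\ip ae^4\le O\big(\E(u^TMu)^2\big)+\tO(h^2/\sqrt\Lambda). \]
\end{theorem}

\subsection{Conditional cumulants}
Let $\Theta$ be an observation of $v$ of strength $t$. Let $B$ be the covariance matrix of $v$ given $\Theta$, and let $\kappa$ be the expectation of the fourth cumulant tensor of $v$ given $\Theta$. We call $\kappa$ the \emph{mean cumulant} of the observation. We use three standard facts, see \cite{El,EM}.

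First, the capacity of the Gaussian channel gives $\mathrm I(v;\Theta)\le t\,\E\|v\|^2$. Second, the observation can be realized as $\tau v+\beta_\tau$ for a Brownian motion $\beta$, and the earlier part of this path carries no further information on $v$. The conditional means $m_\tau$ form a martingale with $\frac d{d\tau}\E m_\tau m_\tau^T=\E B_\tau^2$. Therefore
\begin{equation}\label{eq:Bsq}
\E B^2\preceq t^{-1}\E vv^T.
\end{equation}
Third, fix $\tau$. Given $\theta=\sqrt\tau v+\xi$, the law of $v$ is tilted by $\exp(\sqrt\tau\ip\theta v-\tau\|v\|^2/2)$, so its fourth cumulant is $\tau^{-1}\nabla_\theta^2B$. Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\kappa=\E\big[\tau^{-1}B\otimes(\xi\xi^T-I)\big].
\end{equation}

We also need a way to \emph{split} a position $i$ of a tensor $\T$. The Gram matrix associated with $\|\T\|_{\{i\}}$ has trace $\|\T\|_F^2$. Group its eigenvalues dyadically, keeping those below $\|\T\|_F^2/r$ together. This decomposes the space of position $i$ into $O(\log r)$ orthogonal subspaces $E_i$, each with a number $\alpha_i\le1$, such that $\dim E_i\le2/\alpha_i^2$ and the restriction $\T'$ of $\T$ to $E_i$ has $\|\T'\|_{\{i\}}\le\alpha_i\|\T\|_F$. Restricting a position to a subspace never increases any norm $\|\cdot\|_J$.

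\begin{lemma}\label{lem:tensor}
Let $\E\|v\|^4\le r^3$, and let $\eta,\eta_i,\eta_j,\lambda\ge r^{-20}$.
\begin{enumerate}
\item[(a)] Let $\T\in E_1\otimes\dots\otimes E_4$ and $i\ne j$. If $\E\|P_{E_i}v\|^2\le\eta_i$ and $\E\|P_{E_j}v\|^2\le\eta_j$, then $|\ip\kappa\T|=\tO(\sqrt{\eta_i\eta_j}/t)N_{ij}(\T)$.
\item[(b)] If $P_E(\E vv^T)P_E$ has norm at most $\lambda$ and trace at most $\eta$, then the restriction of $\kappa$ to $\R^d\otimes E^{\otimes3}$ has Frobenius norm $\tO(\sqrt{\lambda\eta}/t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) As $\kappa$ is symmetric, we may take $(i,j)=(1,2)$. The trace norm of $P_{E_1}BP_{E_2}$ is at most $Y=(\tr(P_{E_1}B)\tr(P_{E_2}B))^{1/2}$. So \eqref{eq:ibp} gives $|\ip\kappa\T|\le t^{-1}\E[\|Z(\xi)\|Y]$. We have $\E Y\le\sqrt{\eta_1\eta_2}$ and $\E Y^2\le r^3$. Hence for $p=\log r$ the $L^{p/(p-1)}$ norm of $Y$ is $O(\sqrt{\eta_1\eta_2})$. Now apply H\"older's inequality and Lemma \ref{lem:nck}.

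(b) Take a tensor of Frobenius norm $1$ in $\R^d\otimes E^{\otimes3}$ and split positions $2,3,4$. It suffices to bound $\ip\kappa\T$ for each of the resulting blocks $\T$. Put $\eta_i=\min(\eta,2\lambda/\alpha_i^2)$. Then $\sqrt{\eta_i\eta_j}\max(\alpha_i,\alpha_j)\le\sqrt{2\lambda\eta}$. By (a), it is enough to write $\T$ as a sum of four tensors, each of which has $N_{ij}=O(\max(\alpha_i,\alpha_j))$ for some distinct $i,j\in\{2,3,4\}$.

Let $\{i,j,k\}=\{2,3,4\}$. Take the singular value decomposition $\T=\sum_ls_lP_l\otimes Q_l$, where the matrices $P_l$ occupy positions $(1,k)$ and the matrices $Q_l$ occupy positions $(i,j)$. Then
\[ \sum s_l^2P_l^TP_l\preceq\alpha_k^2I,\qquad\sum s_l^2Q_lQ_l^T\preceq\alpha_i^2I,\qquad\sum s_l^2Q_l^TQ_l\preceq\alpha_j^2I. \]
Let $\T^k$ be the sum of the terms with $s_l>\alpha_k$. Clearly $\|\T^k\|_{\{m\}}\le\alpha_m$ for $m=2,3,4$. The Cauchy--Schwarz inequality for operators, with sums over these terms only, gives
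\[ \|\T^k\|_{\{1,i\}}^2\le\Big\|\sum s_lQ_lQ_l^T\Big\|\,\Big\|\sum s_lP_l^TP_l\Big\|\le\frac{\alpha_i^2}{\alpha_k}\cdot\alpha_k=\alpha_i^2. \]
Likewise $\|\T^k\|_{\{1,j\}}\le\alpha_j$. Hence $N_{ij}(\T^k)\le\max(\alpha_i,\alpha_j)$. Finally, $\|\T-\T^k\|_{\{1,k\}}\le\alpha_k$. So $\T^0=\T-\T^2-\T^3-\T^4$ satisfies $\|\T^0\|_{\{1,m\}}\le3\alpha_m$ and $\|\T^0\|_{\{m\}}\le4\alpha_m$ for $m=2,3,4$. Thus $N_{23}(\T^0)\le4\max(\alpha_2,\alpha_3)$.
\end{proof}

\begin{lemma}\label{lem:pairs}
Let $e$ be $c$-regular with mean zero, and let $P$ be a spectral projection of $M$. Let $\kappa'$ be the mean cumulant of an observation $\Theta$ of $v=Pe$ of strength $s$, where $1\le s\le c\le r$. For symmetric matrices $Q_1,Q_2$ on the range of $P$,
\[ |\ip{\kappa'}{Q_1\otimes Q_2}|=\tO(1/s)\sqrt{\tr(Q_1^2M)\tr(Q_2^2M)}. \]
\end{lemma}
\begin{proof}
Let $b=v-m_\tau$ be the residual. Then
\[ \ip{\kappa'}{Q_1\otimes Q_2}=\E\Cov(b^TQ_1b,b^TQ_2b\mid\Theta)-2\,\E\tr(Q_1BQ_2B). \]
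Both expectations are positive semidefinite forms. So it suffices to bound each by $\tO(V/s)$ when $Q_1=Q_2=Q$ and $V=\tr(Q^2M)$. The second is at most $\E\tr(Q^2B^2)\le V/s$ by \eqref{eq:Bsq}. The first is at most $2\Var(v^TQv)+8\,\E\ip{Qm_\tau}b^2$, and \eqref{eq:R2} bounds the variance.

For the remaining term put $\tau_j=(1-2^{-j})\tau$. The function $x\mapsto\E\|Qm_x\|^2$ increases from $0$ to at most $V$, and any fixed $x$ lies in $[\tau_j,\tau]$ with probability at most $2^{1-j}$. Hence $z_j=Q(m_{\tau_{j+1}}-m_{\tau_j})$ satisfies
\[ \E\|z_j\|^2\le\E\|Q(m_\tau-m_{\tau_j})\|^2\le2^{1-j}V. \]
The slope of the observed path between times $\tau_{j+1}$ and $\tau$ equals $v$ plus Gaussian noise of variance at most $2^{j+1}/s$ in each direction. Given $\tau$, this noise is independent of $z_j$. The conditional mean is the best estimator, so $\E\ip{z_j}b^2\le4V/s$. For $J=\lceil\log_2r\rceil$ we also have $\E\ip{Q(m_\tau-m_{\tau_J})}b^2=O(V/s)$, because $\|b\|\le2$. Since $m_0=0$, adding these $J+1$ terms in $L^2$ completes the proof.
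\end{proof}

\subsection{Proof of Theorem \ref{thm:fourth}}
Let $A$ and $\kappa$ be the conditional covariance and the mean cumulant of the observation of $u$. By Jensen's inequality and \eqref{eq:Bsq},
\begin{gather}
\E aa^T\preceq I,\qquad\E A^2\preceq I/t,\qquad a^TMa\le4h^2,\qquad\tr(AM)\le4h^2,\label{eq:a1}\\
\E(\tr AM)^2\le\E(a^TMa)^2\le16\,\E(u^TMu)^2.\label{eq:a2}
\end{gather}
All other random objects below are independent of $u$ and its observation. Multiplying $e$ by a random sign, we may assume that it has mean zero.

Decompose $\R^d$ into the subspace $E_*$ on which $M$ has eigenvalues larger than $1/c$, and $J=O(\log r)$ \emph{pieces}. On a piece, $M$ has eigenvalues in $(\lambda/2,\lambda]$ for some $\lambda\le1/c$, which we call the \emph{scale} of the piece. A piece of scale $\lambda$ has dimension at most $6/\lambda$.

\paragraph{Step 1: a moment identity.}
Observe a random vector $v$, obtaining $\Theta$. Let $m,b,B,\kappa'$ be the conditional mean, residual, conditional covariance and mean cumulant, and put $H=\E[vv^T\mid\Theta]=B+mm^T$. Expanding conditional fourth moments in cumulants, first for $a$ and then for $b$, gives
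\[ \E\ip ab^4=3\,\E(b^TAb)^2+\ip\kappa{\kappa'}+3\,\E\big[(a^TBa)^2-(\tr AB)^2-2\tr(ABAB)\big]. \]
Since $v=b+m$ and $\E(b^TAb)^2\le16\,\E(v^TAv)^2$, it follows that
\begin{equation}\label{eq:star}
\E\ip av^4=O\big(|\ip\kappa{\kappa'}|+\E(v^TAv)^2+\E(a^THa)^2\big).
\end{equation}

\paragraph{Step 2: vectors of small norm.}
A few large eigenvalues of $H$ could dominate the last term of \eqref{eq:star}. We control them by a recursion. Fix a piece $E$ of scale $\lambda$, and put $c_q=2^{-q}c$ and $\lambda_q=2^q\lambda$. Say that a random vector $v\in E$ has \emph{type $q$} if $\E\|v\|^2\le\Lambda^{-q}$ and
\begin{equation}\label{eq:type}
\log\E\exp(c_qv^TLv)\le c_q\lambda_q\tr L\qquad\text{whenever }0\preceq L\preceq I.
\end{equation}
By \eqref{eq:R1}, $P_Ee$ has type $0$. Let $F_q$ be the supremum of $\E\ip av^4$ over all $v$ of type $q$.

\medskip\noindent\emph{Claim.} Let $v$ have type $q$ and mean zero. Let $\Theta$ be any random variable with $\mathrm I(v;\Theta)\le c_q\Lambda^{-q-2}$. Let $H_>$ be the part of $H=\E[vv^T\mid\Theta]$ with eigenvalues larger than $2\lambda_q$. Then $\E(a^TH_>a)^2\le10F_{q+1}$.

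\medskip
To prove this, apply \eqref{eq:gibbs} and \eqref{eq:type} to the conditional law of $v$, with $L$ the projection onto the range of $H_>$. This gives $\E\tr H_>\le2\Lambda^{-q-2}$. Write $H_>=H_1+H_2$, where $H_1$ carries the eigenvalues that are at most $1/(2c_q)$.

Given $\Theta$, let $v_1$ be a centered Gaussian with covariance $H_1$. For $0\preceq L\preceq I$,
\[ \E[\exp(c_{q+1}v_1^TLv_1)\mid\Theta]=\det(I-c_qLH_1)^{-1/2}\le\exp(c_q\tr LH)\le\E[\exp(c_qv^TLv)\mid\Theta]. \]
So $v_1$ has type $q+1$, and $\E(a^TH_1a)^2\le F_{q+1}$.

Next let $\phi=H_2^{1/2}H^{-1}v$, inverting $H$ on its range. Let $\Theta'$ be $\phi$ plus a fresh standard Gaussian vector, and let $v_2=\E[v\mid\Theta,\Theta']$. Given $\Theta$, we have $\E v_2\Theta'^T=H_2^{1/2}$ and $\E\Theta'\Theta'^T\preceq2I$. Hence $\E[v_2v_2^T\mid\Theta]\succeq H_2/2$. Moreover,
\[ \mathrm I(v;\Theta'\mid\Theta)\le\tfrac12\E\|\phi\|^2=\tfrac12\E\rank H_2\le c_q\,\E\tr H_2, \]
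so $\mathrm I(v;\Theta,\Theta')\le3c_q\Lambda^{-q-2}$. As $c_q\lambda_q\le1$, \eqref{eq:type} gives $\E\exp(c_q\ip vz^2)\le3$ for unit vectors $z$. Since $v$ is centered, $\log\E\exp\ip vz=O(\|z\|^2/c_q)$ for all $z$. Applying \eqref{eq:gibbs} with $z$ a suitable multiple of $v_2$ gives
\[ \E\|v_2\|^2=O(\mathrm I(v;\Theta,\Theta')/c_q)\le\Lambda^{-q-1}. \]
By Jensen's inequality $v_2$ inherits \eqref{eq:type}, so it has type $q+1$. Thus $\E(a^TH_2a)^2\le4F_{q+1}$, and the Claim follows.

\medskip
Let $q_0$ be least with $\Lambda^{q_0}\ge r^{10}$, so that $q_0=o(\log r)$. Let $v$ have type $q$, where $1\le q<q_0$. After multiplying by a random sign it has mean zero. Apply \eqref{eq:star} to an observation of strength $c_q\Lambda^{-2}$, and bound the three terms as follows.

By Lemma \ref{lem:tensor}(b), applied to both $u$ and $v$,
\[ |\ip\kappa{\kappa'}|=\tO\bigg(\frac{\sqrt{\dim E}}t\cdot\frac{\sqrt{\lambda_q\Lambda^{-q}}}{c_q\Lambda^{-2}}\bigg)=\tO(4^q\Lambda^{-q/2}h^2). \]

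For the second term, write $P_EAP_E=\sum_lA_l$, grouping the eigenvalues dyadically and keeping those below $1$ together. There are $O(\log r)$ summands. By \eqref{eq:type} and \eqref{eq:a1}, with probability $1-r^{-\omega(1)}$ all $l$ satisfy
\[ v^TA_lv\le\lambda_q\tr A_l+\|A_l\|(\log r)^2/c_q\le2^{q+3}h^2+\|A_l\|(\log r)^2/c_q. \]
The exceptional event contributes $r^{-\omega(1)}$, since \eqref{eq:type} gives $\E\|v\|^{2k}=O(2^{qk})$ for fixed $k$. Also $\sum_l\|A_l\|v^TA_lv\le v^T(A+2A^2)v$. Hence, by \eqref{eq:a1},
\[ \E(v^TAv)^2=\tO\Big(\E\sum_l(v^TA_lv)^2\Big)=\tO\Big(2^q\Lambda^{-q}\Big(h^2+\frac1{ct}\Big)\Big)=\tO(2^q\Lambda^{-q}h^2). \]

For the third term, $a^T(H-H_>)a$ is at most $2\lambda_q\|P_Ea\|^2\le2^{q+4}h^2$ and has mean at most $\Lambda^{-q}$. The Claim applies to $H_>$. Altogether,
\[ F_q\le\tO(4^q\Lambda^{-q/2}h^2)+O(F_{q+1}). \]
A vector of type $q_0$ has $\E\|v\|^4\le(\E\|v\|^2\,\E\|v\|^6)^{1/2}\le r^{-5+o(1)}$, so $F_{q_0}\le r^{-3+o(1)}$. Iterating the recursion yields
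\begin{equation}\label{eq:F1}
F_1=\tO(h^2/\sqrt\Lambda).
\end{equation}

\paragraph{Step 3: the vector $e$.}
Apply \eqref{eq:R2} with $Q=P_{E_*}aa^TP_{E_*}$. As $\|P_{E_*}a\|^2\le c\,a^TMa$, this gives $\E\ip a{P_{E_*}e}^4\le2\,\E(a^TMa)^2$. It remains to treat $v=e-P_{E_*}e$. We apply \eqref{eq:star} to an observation of strength $s=c/\Lambda^2$.

By \eqref{eq:R2} and \eqref{eq:a1}, the second term of \eqref{eq:star} is at most $\E(\tr AM)^2+3/(ct)$.

For the third term, use $H\preceq J\sum_EP_EHP_E$ and apply the Claim with $q=0$ in each piece. By \eqref{eq:F1} we get $a^THa\le4J\,a^TMa+Z$, where $Z\ge0$ and $\E Z^2=\tO(h^2/\sqrt\Lambda)$. Consequently,
\[ a^THa\le a^TMa+\min\big(a^T(H-M)_+a,\ 16Jh^2\big)+Z. \]
From \eqref{eq:gibbs} and \eqref{eq:R1} we have $\E\tr(H-M)_+\le\mathrm I(v;\Theta)/c\le\Lambda^{-2}$. So the minimum has second moment at most $16Jh^2\Lambda^{-2}$. In view of \eqref{eq:a2}, all the terms considered so far obey the required bound.

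Finally we bound $\ip\kappa{\kappa'}$. Let $\T$ be the restriction of $\kappa'$ to a product of four pieces. By symmetry assume that their scales satisfy $\ell_1\ge\ell_2\ge\ell_3\ge\ell_4$. Lemma \ref{lem:tensor}(b), applied to the sum of all pieces of scale at most $\ell_2$, and Lemma \ref{lem:pairs} give
\[ \|\T\|_F=\tO(\sqrt{\ell_2}/s),\qquad\|\T\|_{\{1,3\}},\ \|\T\|_{\{1,4\}}=\tO(\sqrt{\ell_1\ell_2}/s). \]
Split positions $1$ and $2$. Consider a resulting block $\T'$, of dimensions $n_1\le6/\ell_1$ and $n_2\le6/\ell_2$ in these positions. For $i=1,2$ we have $\sqrt{n_1n_2}\,\|\T'\|_{\{i\}}\le\sqrt{12/\ell_2}\,\|\T\|_F$. Therefore $\sqrt{n_1n_2}\,N_{12}(\T')=\tO(1/s)$. Lemma \ref{lem:tensor}(a), applied to $u$, gives $|\ip\kappa{\T'}|=\tO(1/(ts))=\tO(h^2/\Lambda^2)$. Summing over the $\tO(1)$ blocks finishes the proof. \qed

\section{Zero Submatrices of Low-Rank Matrices}
We turn to Theorem \ref{thm:main}. The entries of $S$ generate a field that embeds in $\mathbb C$. For a generic $\zeta\in\mathbb C$, the real part of $\zeta S$ has the same support as $S$ and rank at most $2r$. So we may assume that $S$ is real. By enlarging $r$ and $C$, we may also assume that $r$ is large.

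Let $\chi$ be the $0/1$ matrix indicating the nonzero entries of $S$. Put
\[ K=\sqrt{\eps r},\qquad c=K\Lambda^5,\qquad\gamma=1/400. \]
A \emph{level} is a number $h\in\{1,2,4,\dots\}$ with $h^2\le4r$. It is \emph{low} if $h^2\le r/(K\Lambda)$. Let $t_h=\Lambda^4/(ch^2)=1/(K\Lambda h^2)$.

\begin{lemma}\label{lem:stable}
There are distributions $\mu$ on a set $X$ of rows and $\nu$ on a set $Y$ of columns, and vectors $u_x,w_y\in\R^d$ with $d\le r$, with the following properties.
\begin{enumerate}
\item[(i)] Pointwise, $\mu$ and $\nu$ are at most $2\exp(K)$ times the uniform distributions on all rows and all columns, respectively.
\item[(ii)] We have $\chi_{xy}=0$ if and only if $\ip{u_x}{w_y}=0$. Moreover, $\E_\mu u_xu_x^T=I$, $\|u_x\|^2\le4r$, and $\E_\mu\chi_{xy}\le8\eps$ for all $y\in Y$.
\item[(iii)] For $y\in Y$, the matrix $G_y=\E_\mu\chi_{xy}u_xu_x^T$ satisfies $G_y\preceq8\eps I+\Delta_y$, where $\|\Delta_y\|\le2$ and $\|\Delta_y\|_F^2\le K\Lambda$.
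\item[(iv)] For a low level $h$, let $\Theta_h$ be an observation of $u_x$, $x\sim\mu$, of strength $t_h$. For each $y\in Y$ there are $\beta_h(y)\ge0$ with $\sum_hh^2\beta_h(y)\le\Lambda^{-1/2}$ such that every event $\mathcal E$ determined by $\Theta_h$ satisfies $\Pr[\chi_{xy}=1,\mathcal E]\le8\eps\Pr[\mathcal E]+\beta_h(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu_0,\nu_0$ be the uniform distributions, and let $(\mu_*,\nu_*)$ minimize
\[ \mu'^T\chi\nu'+\tfrac Kr\big(\KL(\mu'\|\mu_0)+\KL(\nu'\|\nu_0)\big) \]
over pairs of distributions $(\mu',\nu')$. The minimum is at most $\eps$. By \eqref{eq:gibbs}, we have $\mu_*=\mu_0\exp(-\frac rK\chi\nu_*)/Z$ with $Z\ge\exp(-\eps r/K)$. So $\mu_*\le\exp(K)\mu_0$, and likewise for $\nu_*$.

Put $\chi^\circ_{xy}=\chi_{xy}-(\chi\nu_*)_x-(\mu_*^T\chi)_y+\mu_*^T\chi\nu_*$. Replacing only $\mu_*$ by $\mu'$ increases the functional by exactly $\frac Kr\KL(\mu'\|\mu_*)$, and similarly for $\nu_*$. Replacing both therefore gives
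\[ \mu'^T\chi^\circ\nu'+\tfrac Kr\big(\KL(\mu'\|\mu_*)+\KL(\nu'\|\nu_*)\big)\ge0. \]
The function $\mu'^T\chi^\circ$ has mean zero under $\nu_*$. Let $B$ be the set where it is positive, and take $\nu'=(1-1_B+\nu_*(B))\nu_*$. We obtain, for every $\mu'$,
\begin{equation}\label{eq:stable}
\E_{y\sim\nu_*}\big|\E_{x\sim\mu'}\chi^\circ_{xy}\big|\le\tfrac{2K}r\big(\KL(\mu'\|\mu_*)+1\big).
\end{equation}

Discard the rows with $(\chi\nu_*)_x>4\eps$ and the columns with $(\mu_*^T\chi)_y>4\eps$. The remaining entries satisfy $\chi\le\chi^\circ+8\eps$. Apply Lemma \ref{lem:scale} to the remaining rows with $\tau=4r\mu_*$. This gives a set $X$ with $\mu_*(X)\ge1/2$, and we let $\mu=\mu_*(\cdot\mid X)$. Scaling row $x$ by $\sqrt{z_x/\mu(x)}$ and changing basis gives (ii).

Put $\Delta_y=\E_\mu\chi^\circ_{xy}u_xu_x^T$. For $u_z\ne0$, the distribution $\mu_z(x)=\mu(x)\ip{u_x}{u_z}^2/\|u_z\|^2$ is at most $8r\mu_*$. We have
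\[ \|\Delta_y\|_F^2=\E_{z\sim\mu}\chi^\circ_{zy}\,u_z^T\Delta_yu_z\le2\,\E_{z\sim\mu}\|u_z\|^2\big|\E_{x\sim\mu_z}\chi^\circ_{xy}\big|. \]
So \eqref{eq:stable} gives $\E_{\nu_*}\|\Delta_y\|_F^2=O(K\log r)$.

Put $\beta_h(y)=\E\big|\E[\chi^\circ_{xy}\mid\Theta_h]\big|$. For a low level we have $\mathrm I(x;\Theta_h)\le t_hr$ and $t_hr\ge1$. So \eqref{eq:stable} gives $\E_{\nu_*}h^2\beta_h(y)=O(1/\Lambda)$. By Markov's inequality, (iii) and (iv) hold on a set $Y$ of remaining columns with $\nu_*(Y)\ge1/2$. Take $\nu=\nu_*(\cdot\mid Y)$.
\end{proof}

Suppose that many columns have a vector concentrated on their support. We show that, within a large subfamily, these vectors also have substantial norm on each other's supports.

\begin{lemma}\label{lem:capture}
There is an absolute constant $\gamma_1>0$ such that the following holds if $\eps_0$ is small enough. Let $\nu_1$ be a distribution on $Y$, and for $y$ in its support let $e_y$ be a unit vector with $e_y^TG_ye_y\ge\gamma/4$. Then there is a distribution $\nu_2$ with $\KL(\nu_2\|\nu_1)\le c\log r$ such that $\bar G=\E_{\nu_2}G_y$ satisfies $\E_{\nu_2}e_y^T\bar Ge_y\ge\gamma_1$.
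\end{lemma}
\begin{proof}
Use Lemma \ref{lem:reg} to choose $\nu_2$ under which $e_y$ is $c$-regular, with matrix $M$. Draw $x\sim\mu$ and $y\sim\nu_2$ independently. Put $\varphi=\ip{u_x}{e_y}$ and $\sigma=(u_x^TMu_x)^{1/2}$, so that $\E\varphi^2=1$ and $\E\sigma^2\le3$. Let $D\ge2$ be a constant, and let $\mathcal A_h$ be the event $\sigma\le2h/D$. Dividing according to the size of $|\varphi|$ gives
\begin{equation}\label{eq:levels}
\gamma/4\le\E\chi_{xy}\varphi^2\le8\eps+D^2\tr(\bar GM)+\sum_h4h^2\Pr[\chi_{xy}=1,\ |\varphi|>h,\ \mathcal A_h].
\end{equation}

For each level we define an estimate $\varphi_h$ of $\varphi$ such that
\begin{equation}\label{eq:est}
\E(\varphi-\varphi_h)^41_{\mathcal A_h}\le O(\E\sigma^41_{\mathcal A_h})+\tO(h^2/\sqrt\Lambda).
\end{equation}
If $h$ is low, let $m_h$ be the function that takes an observation of $u_x1_{\mathcal A_h}$ of strength $t_h$ to the conditional mean. Put $\varphi_h=\ip{m_h(\Theta_h)}{e_y}$. On $\mathcal A_h$ the observations of $u_x$ and $u_x1_{\mathcal A_h}$ coincide, so \eqref{eq:est} follows from Theorem \ref{thm:fourth}. If $h$ is not low, put $\varphi_h=0$. Then \eqref{eq:R2} gives $\E_y\varphi^4\le\sigma^4+4r\sigma^2/c$, and \eqref{eq:est} follows from $r/c\le h^2\Lambda^{-4}$.

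Let $q_h=\Pr[|\varphi-\varphi_h|>h/4,\ \mathcal A_h]$. Since $\sum_hh^{-2}\sigma^41_{\mathcal A_h}=O(\sigma^2/D^2)$, inequality \eqref{eq:est} implies $\sum_hh^2q_h=O(D^{-2})+o(1)$. Set $\beta_h=0$ for levels that are not low. By Lemma \ref{lem:stable}(iv), the probability in \eqref{eq:levels} is at most
\[ q_h+\Pr[\chi_{xy}=1,\ |\varphi_h|>h/2]\le q_h+8\eps\Pr[|\varphi_h|>h/2]+\E\beta_h(y). \]
Here $\Pr[|\varphi_h|>h/2]\le q_h+\Pr[|\varphi|>h/4]+\Pr[\sigma>2h/D]$. Summing over $h$, we find
\[ \gamma/4\le D^2\tr(\bar GM)+O(D^{-2}+\eps D^2)+o(1). \]
Choose $D$ large and then $\eps_0$ small, so that $\tr(\bar GM)\ge\gamma/(8D^2)$. Since $\tr(\bar GM)\le2\,\E e_y^T\bar Ge_y+1/r$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:subspace}
If $\eps_0$ is small enough, there are $Y'\subseteq Y$ with $\nu(Y')\ge\exp(-\tO(c))$ and a subspace $V\subseteq\R^d$ of codimension $\tO(K\Lambda)$ such that $\|P_VG_yP_V\|\le\gamma$ for all $y\in Y'$.
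\end{lemma}
\begin{proof}
Start with $Y'=Y$ and $V=\R^d$. Write $G_y'=P_VG_yP_V$ and $p=\lceil\log_2(2r)\rceil$. If $\|G_y'\|\le\gamma$ on at least half of the $\nu$-measure of $Y'$, keep that part and stop. Otherwise let $\nu_1$ be $\nu$ conditioned on the other part of $Y'$.

For $y$ in this part put $\varrho_y=(G_y')^p/\tr(G_y')^p$. The eigenvalues below $\gamma/2$ contribute at most half of $\tr(G_y')^p$, so $\tr(\varrho_yG_y)\ge\gamma/4$. Let $(z_i)$ be an orthonormal eigenbasis of $G_y'$ in $V$, and write $\varrho_y=\sum\rho_iz_iz_i^T$. For any choice of signs, $e_y=\sum\pm\sqrt{\rho_i}z_i$ is a unit vector with $e_y^TG_ye_y\ge\gamma/4$. Averaging over the signs shows that they can be chosen so that $\E_\mu[\ip{u_x}{e_y}^4/u_x^T\varrho_yu_x]\le3$, where $0/0=0$.

Let $\nu_2$ and $\bar G$ be given by Lemma \ref{lem:capture}. We have $\bar G=\E_\mu\pi(x)u_xu_x^T$ with $0\le\pi\le1$, so the Cauchy--Schwarz inequality gives $(e_y^T\bar Ge_y)^2\le3\tr(\varrho_y\bar G)$. Thus $\E_{\nu_2}\tr(\varrho_y\bar G)\ge4\gamma_2$, where $\gamma_2=\gamma_1^2/12$. Let $E$ be spanned by the eigenvectors of $\E_{\nu_2}\Delta_y$ with eigenvalue above $\gamma_2$, and assume $8\eps_0\le\gamma_2$. By Lemma \ref{lem:stable}(iii), $\dim E=O(K\Lambda)$ and $\bar G\preceq2\gamma_2I+2P_E$. So the set of $y$ with $\tr(\varrho_yP_E)\ge\gamma_2/2$ has $\nu_2$-measure at least $\gamma_2/2$, and hence $\nu_1$-measure $\exp(-O(c\log r))$.

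Replace $Y'$ by this set, and $V$ by $V'=V\cap E^\perp$. For each remaining $y$, Jensen's inequality in an eigenbasis of $P_{V'}G_yP_{V'}$ gives
\[ \tr(P_{V'}G_yP_{V'})^p\le\tr\big(P_{V'}(G_y')^p\big)\le(1-\gamma_2/2)\tr(G_y')^p. \]
The quantity $\tr(G_y')^p$ is initially at most $r$, and it exceeds $\gamma^p$ whenever $\|G_y'\|>\gamma$. So the process stops after $O(\log r)$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $Y'$ and $V$ from Lemma \ref{lem:subspace}, and draw $N=r^4$ independent rows $x_1,\dots,x_N$ from $\mu$. The empirical versions of $I=\E_\mu u_xu_x^T$ and of each $G_y$ have mean square Frobenius error at most $16r^2/N=o(1)$. So with probability $1-o(1)$ the following statements hold.
\begin{enumerate}
\item We have $N^{-1}\sum_iu_{x_i}u_{x_i}^T\succeq I/2$.
\item There is $Y''\subseteq Y'$ with $\nu(Y'')\ge\nu(Y')/2$ such that for all $y\in Y''$, the set $R_y=\{i:\chi_{x_iy}=1\}$ has size at most $N/4$, and $N^{-1}\sum_{i\in R_y}\ip{u_{x_i}}w^2\le2\gamma\|w\|^2$ for all $w\in V$.
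\item If a subspace is spanned by sampled vectors and contains at least $3N/4$ of them, then it contains $u_x$ for a set of rows of $\mu$-measure at least $1/2$.
\end{enumerate}
For the third statement, there are at most $(N+1)^r$ choices of at most $r$ spanning indices. By Chernoff's bound, each gives a violation with probability $\exp(-\Omega(N))$.

Fix such a sample. Let $W$ and $W_0$ be the images of $\R^d$ and $V$ under $w\mapsto(\ip{u_{x_i}}w)_{i\le N}$. Since $4\gamma=1/100$, each $R_y$ with $y\in Y''$ is a light support. By Lemma \ref{lem:patterns} there are only $\exp(\tO(K\Lambda))$ of these. So some set $R$ equals $R_y$ for a set of columns of $\nu$-measure $\exp(-\tO(c))$.

For all these columns, $w_y$ is orthogonal to the span of $\{u_{x_i}:i\notin R\}$. This span contains the vectors of a set of rows of $\mu$-measure at least $1/2$. By Lemma \ref{lem:stable}(i), we conclude that $z(S)\ge\exp(-\tO(c))$. As $c=\sqrt{\eps r}\,(\log r)^{5C_0}$, the theorem follows.
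\end{proof}

\section{Applications}
\subsection{Points and hyperplanes}
Evaluating the affine equations of a family of hyperplanes in $\R^d$ at a family of points gives a matrix of rank at most $d+1$. We obtain the incidence form of Lovett's conjecture \cite{HMST,SS}, with the same two restrictions as in Theorem \ref{thm:main}.
\begin{theorem}
Let $1/d\le\eps\le\eps_0$. Suppose that $n$ points and $n$ hyperplanes in $\R^d$ have at least $(1-\eps)n^2$ incidences. Then some affine subspace contains $n\exp(-\sqrt{\eps d}\,\log^{O(1)}d)$ of the points and lies in as many of the hyperplanes.
\end{theorem}

\subsection{Orthogonality and unit distances}
Let $v_1,\dots,v_n\in\R^d$. As observed in \cite[Section 4]{ABGMM}, the matrices $(\ip{v_i}{v_j})$ and $(1-\|v_i-v_j\|^2)$ have rank at most $d+2$. When the diagonal has no zeros, the rows and columns of an all-zero submatrix have disjoint index sets.
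\begin{theorem}
Let $1/d\le\eps\le\eps_0$. Let $G$ be the orthogonality graph of $n$ nonzero vectors in $\R^d$, or the unit distance graph of $n$ points in $\R^d$. If $G$ has at least $(1-\eps)n^2/2$ edges, then it contains a complete bipartite graph with both sides of size at least $n\exp(-\sqrt{\eps d}\,\log^{O(1)}d)$.
\end{theorem}

\subsection{Rigid matrices}
Lovett \cite{Lo} showed that his conjecture yields explicit rigid matrices. With constant $\eps$, his argument gives matrices whose rank survives a constant fraction of changes. Take a prime $p\in(n,2n)$, let $B$ be the $n\times(r+1)$ integer matrix with entries $i^j\bmod p$ for $1\le i\le n$ and $0\le j\le r$, and put $M=BB^T$.
\begin{theorem}
There is a constant $C'$ such that for large $n$ and $r=\lfloor\log^2n/(\log\log n)^{C'}\rfloor$, every complex matrix of rank at most $r$ differs from $M$ in more than $\eps_0n^2$ entries.
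\end{theorem}
\begin{proof}
Any $r+1$ rows of $B$ are independent modulo $p$, so all minors of $M$ of order $r+1$ are nonzero. Suppose that $L$ has rank at most $r$ and differs from $M$ in at most $\eps_0n^2$ entries. Then $M-L$ has rank at most $2r+1$. By Theorem \ref{thm:main} it has an all-zero submatrix of side at least $\sqrt n>r$. So $L$ has a nonzero minor of order $r+1$, a contradiction.
\end{proof}
The first constant-fraction rigidity bound at superlogarithmic rank was obtained recently by Alman \cite{Al}, for the Walsh--Hadamard matrix. See Tomar \cite{To} for recent explicit bounds at larger ranks.

\section{Concluding Remarks and Open Problems}
\begin{itemize}
\item It remains to remove the polylogarithmic factor from Theorem \ref{thm:main}, and to cover all $\eps<1/2$. We used the smallness of $\eps$ to deduce, from a bounded fourth moment, that an $\eps$ fraction of the rows carries little of the second moment.
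\item Both key results depend on the Euclidean structure. The minrank bound of \cite{ABGMM} holds uniformly over all fields, and we do not know whether the same is true of Theorem \ref{thm:main}.
\item We do not know whether the bound in Lemma \ref{lem:patterns} can be lowered to $N^{O(k)}$, which is its order when $W_0=\{0\}$.
\end{itemize}

\end{document}
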